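\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\spr}{\operatorname{sp}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\vol}{\operatorname{vol}}

\title[Katok's entropy conjecture]
{Katok's entropy conjecture for three-manifolds\\ and for products of negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
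We prove Katok's entropy conjecture in dimension three: the topological entropy of every continuous self-map of a closed aspherical $3$-manifold is at least the logarithm of its spectral radius in homology. More precisely, all continuous self-maps of a closed oriented $3$-manifold satisfy this inequality if and only if the manifold has an aspherical prime summand and no summand $S^2\times S^1$. In arbitrary dimension, we prove the conjecture for products of negatively curved manifolds and locally symmetric spaces of non-positive curvature. The simplicial semi-norm is used to trace the growth in homology back to tori.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a continuous self-map of a closed connected Riemannian manifold $M$. Denote by $N(n,\varepsilon)$ the least cardinality of a cover of $M$ by sets $U$ such that $U,f(U),\dots,f^n(U)$ have diameter at most $\varepsilon$. The {\em topological entropy} of $f$ is
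\[
\htop(f)=\sup_{\varepsilon>0}\ \limsup_{n\to\infty}\frac1n\log N(n,\varepsilon).
\]
Let $\spr(f)$ be the spectral radius of $f_*$ on $H_*(M;\R)$. We say that $f$ satisfies the {\em entropy inequality} if
\begin{equation}\label{eq.EC}
\htop(f)\geq\log\spr(f).
\end{equation}

Shub~\cite{Shub} conjectured that (\ref{eq.EC}) holds for all $C^1$ maps. The main classical results in this direction are the following.

\begin{thm}\label{known}\
\begin{itemize}
\item[(a)] {\normalfont(Manning \cite{Man}).} For every continuous $f$, the spectral radius of $f_*$ on $H_1(M;\R)$ is at most $e^{\htop(f)}$. By duality, (\ref{eq.EC}) holds for homeomorphisms in dimensions at most three.
\item[(b)] {\normalfont(Misiurewicz-Przytycki \cite{MP1}).} If $M$ is oriented and $f$ is $C^1$, then $|\deg(f)|\leq e^{\htop(f)}$.
\item[(c)] {\normalfont(Yomdin \cite{Yom}).} Every $C^\infty$ map satisfies (\ref{eq.EC}).
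\end{itemize}
\end{thm}

Some hypothesis is necessary. The inequality fails for a continuous map of $S^2$~\cite{Shub} and for certain homeomorphisms in higher dimensions~\cite{Pugh}, and a non-invertible $C^1$ counterexample was announced recently~\cite{OAI}. In 1977, Katok proposed that the regularity of the map can be traded for a condition on the manifold:

\begin{conj}[Katok \cite{Kat}]\label{katok}
If the universal covering of $M$ is homeomorphic to a Euclidean space, then every continuous self-map of $M$ satisfies (\ref{eq.EC}).
\end{conj}

This was proved for tori by Misiurewicz and Przytycki~\cite{MP2} and for infranilmanifolds by Marzantowicz and Przytycki~\cite{MaP}; see~\cite{FL} for related results on infra-solvmanifolds of type (R). On these manifolds every map is homotopic to an affine map, which serves as a model for the dynamics. No such model is available in general. Already in dimension three, Theorem \ref{known} gives no control of $H_2$ for a non-invertible map, even a $C^1$ one.

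Our first result determines all closed oriented $3$-manifolds on which the entropy inequality holds without any regularity.

\begin{thm}\label{t:main1}
For a closed oriented $3$-manifold $M$, the following are equivalent:
\begin{itemize}
\item[(i)] every continuous self-map of $M$ satisfies (\ref{eq.EC});
\item[(ii)] the prime decomposition of $M$ contains an aspherical summand and no $S^2\times S^1$;
\item[(iii)] the classifying map $M\longrightarrow B\pi_1(M)$ is injective in real homology.
\end{itemize}
\end{thm}

\begin{cor}\label{c:katok}
Every continuous self-map of a closed aspherical $3$-manifold, orientable or not, satisfies (\ref{eq.EC}). Thus Conjecture \ref{katok} is true in dimension three.
\end{cor}

We also obtain Shub's conjecture for a class that contains all irreducible oriented $3$-manifolds:

\begin{cor}\label{c:shub}
Every $C^1$ self-map of a closed oriented $3$-manifold with no summand $S^2\times S^1$ satisfies (\ref{eq.EC}).
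\end{cor}

Our method comes from the work of Neofytidis~\cite{Neo} on a different question, the existence of Anosov diffeomorphisms on products. Extending an argument of Yano~\cite{Yano}, he excludes the Ruelle-Sullivan eigenclass by following it through the K\"unneth decomposition. His main tools include the facts that, in degrees above one, the non-zero homology classes of a negatively curved factor have positive simplicial semi-norm and are not realizable by products. For the maps considered here, expanding eigenclasses do exist, and we use the same circle of ideas to locate them. Apart from the fundamental class of a $3$-manifold, which is treated separately, they come from products with a torus, and they grow no faster than that torus does. We then show that a torus with a large homology class must be spread out in the universal covering, which forces entropy.

This applies in all dimensions. Call a group {\em toral relatively hyperbolic} if it is finitely generated, torsion-free, and hyperbolic relative to a finite, possibly empty, family of abelian subgroups. We allow the group itself to be free abelian.

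\begin{thm}\label{t:main2}
Let each of $M_1,\dots,M_s$ be either
\begin{itemize}
\item[(a)] a closed aspherical manifold with toral relatively hyperbolic fundamental group, or
\item[(b)] a closed locally symmetric space of non-positive curvature.
\end{itemize}
If a finite covering of the closed manifold $M$ is homotopy equivalent to $M_1\times\cdots\times M_s$, then every continuous self-map of $M$ satisfies (\ref{eq.EC}).
\end{thm}

\begin{cor}
Conjecture \ref{katok} is true for all closed locally symmetric spaces of non-positive curvature, and for all products $M_1\times\cdots\times M_s\times T^k$ in which the $M_i$ are closed and negatively curved.
\end{cor}

\begin{rem}
The maps in these statements may have degree zero, and they need not respect any product structure. Surface factors are allowed. We make no claim about arbitrary aspherical manifolds of dimension at least four. We also do not decide Shub's conjecture for non-invertible $C^1$ maps of $3$-manifolds that have a summand $S^2\times S^1$.
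\end{rem}

\subsection*{Outline of the paper}
Section \ref{prelim} contains the facts that we need about the simplicial semi-norm and entropy. In Section \ref{tori} we study homology classes realized by tori. Theorem \ref{t:main1} and its corollaries are proved in Section \ref{proof1}, and Theorem \ref{t:main2} in Section \ref{proof2}.

\section{Simplicial semi-norm and the size of a map}\label{prelim}

Manifolds are smooth and connected, and maps are continuous. Coefficients are real unless stated otherwise.

\subsection{Simplicial semi-norm}

The simplicial semi-norm $\|\alpha\|_1$ of $\alpha\in H_k(X)$ is the infimum of the $\ell^1$-norms of the singular cycles representing $\alpha$; see~\cite{G}. It does not increase under maps. Hence the {\em null space}
\[
\mathcal N_k(X)=\{\alpha\in H_k(X) \mid \|\alpha\|_1=0\}
\]
is preserved by every self-map, and the induced operator on the normed space $H_k(X)/\mathcal N_k(X)$ has norm at most one. This gives the following form of the observation used in~\cite{Yano,Neo}.

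\begin{lem}\label{l:null}
Let $f$ be a self-map of a finite complex $X$. Every eigenvalue of $f_*$ on $H_k(X)$ of modulus greater than one is an eigenvalue of $f_*$ on $\mathcal N_k(X)$.
\end{lem}

A class $b\in H^k(X)$ is {\em bounded} if it is represented by a bounded singular cocycle. If $\|b\|_\infty$ denotes the infimum of the sup-norms of such cocycles, then
\begin{equation}\label{eq.bounded}
|\langle b,\nu_*z\rangle|\leq\|b\|_\infty\|z\|_1
\end{equation}
for all maps $\nu\colon X'\longrightarrow X$ and all $z\in H_k(X')$. Pull-backs and cup products of bounded classes are bounded.

\begin{lem}\label{l:split}
Let $X$ be a finite connected complex. Every bounded class $b\in H^*(T^j\times X)$ equals $1\times(b|_{X})$.
\end{lem}

\begin{proof}
Let $y\in H_i(T^j)$ with $i\geq1$, and $z\in H_*(X)$. The doubling map of $T^j$ multiplies $y\times z$ by $2^i$. So $\|y\times z\|_1=0$, and $b$ vanishes on $y\times z$. The K\"unneth theorem gives the claim.
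\end{proof}

\subsection{The size of a map}

For every finite connected complex $X$, fix a compact subset $D_X$ of the universal covering $\widetilde X$ that projects onto $X$.

\begin{defn}
Let $M$ be a closed Riemannian manifold. The {\em size} of $\tau\colon X\longrightarrow M$ is the least integer $\size(\tau)$ such that, for some map freely homotopic to $\tau$, the image of $D_X$ under a lift $\widetilde X\longrightarrow\widetilde M$ can be covered by $\size(\tau)$ closed unit balls. For a self-map $f$ of $M$ we put
\[
\eta(f)=\sup_{X,\tau}\ \limsup_{n\to\infty}\frac1n\log\size(f^n\circ\tau)\geq 0.
\]
\end{defn}

A different choice of $D_X$ or of the metric changes sizes by a bounded factor. If $c\colon M\longrightarrow M'$ is a map of closed manifolds, then a lift of $c$ sends unit balls to sets of uniformly bounded diameter. So there is a constant $C$, depending only on $c$, with
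\begin{equation}\label{eq.compose}
\size(c\circ\tau)\leq C\cdot\size(\tau).
\end{equation}

The next statement is proved by the lifting argument of Manning and Bowen~\cite{Man,Bow}; compare also~\cite{MP2}.

\begin{prop}\label{p:eta}
Every self-map $f$ of a closed manifold $M$ satisfies $\eta(f)\leq\htop(f)$.
\end{prop}

\begin{proof}
Choose $0<r<1$ such that any two points of $\widetilde M$ at distance at most $r$ have the same distance as their projections. A lift $\tilde f$ is uniformly continuous, so there is $0<\varepsilon\leq r$ such that $d(x,y)\leq\varepsilon$ implies $d(\tilde fx,\tilde fy)\leq r$. Suppose that $d(x,y)\leq\varepsilon$ and that the projections of $x$ and $y$ stay $\varepsilon$-close up to time $n$. By induction, $d(\tilde f^ix,\tilde f^iy)\leq\varepsilon$ for all $i\leq n$.

Given $\tau\colon X\longrightarrow M$, cover $\tilde\tau(D_X)$ by a finite number $C$ of sets of diameter at most $\varepsilon$. Intersect them with the preimages of the members of a cover realizing $N(n,\varepsilon)$. Each intersection is mapped by $\tilde f^n$ into a unit ball. Hence $\size(f^n\circ\tau)\leq C\cdot N(n,\varepsilon)$.
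\end{proof}

\subsection{Finite coverings}\label{covers}

In a finitely generated group, the intersection of all subgroups of index at most $q$ has finite index, and it is mapped into itself by every endomorphism. So every finite covering of $M$ has a further finite covering to which all self-maps of $M$ lift. If $f'$ is a lift of $f$ to a finite covering, then $\htop(f')=\htop(f)$. Also $\spr(f')\geq\spr(f)$, because the covering is surjective in real homology. It is therefore enough to prove (\ref{eq.EC}) for $f'$.

\section{Homology classes realized by tori}\label{tori}

A homology class of $M$ is {\em toral} if it equals $\tau_*[T^j]$ for some $j\geq1$ and some map $\tau\colon T^j\longrightarrow M$. The size of a map takes no account of multiplicities, so in general it does not bound the homology class. For example, all maps $T^2\longrightarrow S^2$ have bounded size. We show that such a bound does hold for the manifolds that concern us, and that toral classes span the relevant null spaces.

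\subsection{Tori in three-manifolds}

For a closed oriented $3$-manifold, Gabai~\cite[Cor. 6.18]{Gab} proved that the simplicial semi-norm on $H_2$ is twice the Thurston semi-norm. Together with Thurston's description of the null space of the latter~\cite[Theorem 1]{Th}, this gives:

\begin{thm}[Gabai, Thurston]\label{t:GT}
If $M$ is a closed oriented $3$-manifold, then $\mathcal N_2(M)$ is spanned by classes of embedded spheres and tori.
\end{thm}

The following estimate is the main new ingredient in dimension three.

\begin{thm}\label{t:thick3}
Let $N$ be a closed oriented aspherical $3$-manifold and let $|\cdot|$ be a norm on $H_2(N)$. There is a constant $C$ such that
\[
|\tau_*[T^2]|\leq C\cdot\size(\tau)\quad\text{for every map }\tau\colon T^2\longrightarrow N.
\]
\end{thm}

\begin{proof}
Fix a triangulation of $N$. We may take $|\alpha|$ to be the least $\ell^1$-norm of a simplicial cycle representing $\alpha$ in this triangulation. We may also assume that $\tau$ itself realizes the size of its homotopy class.

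The group $\pi_1(N)$ is torsion-free. If $\tau$ is not $\pi_1$-injective, it therefore factors up to homotopy through a circle, and $\tau_*[T^2]=0$. Otherwise $\tau$ lifts to a homotopy equivalence $\hat\tau\colon T^2\longrightarrow\widehat N$, where $\widehat N$ is a covering of $N$. The class $\xi=\hat\tau_*[T^2]$ generates $H_2(\widehat N;\Z)\cong\Z$. The image of $\hat\tau$ is covered by $\size(\tau)$ unit balls, so it lies in a subcomplex $Q\subset\widehat N$ with at most $C\cdot\size(\tau)$ simplices, where $C$ is independent of $\tau$. Represent $\xi$ by an integral simplicial cycle $z$ in $Q$.

We claim that $z$ bounds a locally finite chain. Let $\theta\in H^1_c(\widehat N;\Z)$ be the Poincar\'e dual of $\xi$, and let $\bar\theta$ be its image in $H^1(\widehat N;\Z)$. Since $2\,\theta\cup\theta=0$, every $a\in H^1(\widehat N;\Z)$ satisfies
\[
\langle a\cup\bar\theta,\xi\rangle=\pm\langle a\cup\theta\cup\theta,[\widehat N]\rangle=0.
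\]
The cup product pairing of $T^2$ is non-degenerate, so $\bar\theta=0$. As $\bar\theta$ is dual to the class of $z$ in locally finite homology, the claim follows.

Write $z=\partial u$, and regard $u$ as an integer-valued function on the positively oriented tetrahedra of $\widehat N$. For $m\in\Z$, let $u_m$ be the sum of the tetrahedra on which $u\geq m$. If $u$ takes the values $a\geq b$ on the two sides of a triangle, then this triangle, suitably oriented, has coefficient $a-b$ in $z$. Its coefficient in $\partial u_m$ is $1$ for $b<m\leq a$ and $0$ for all other $m$. Consequently
\[
z=\sum_{m\in\Z}\partial u_m
\]
is a finite sum of cycles in $Q$, each with coefficients in $\{0,\pm1\}$. One of them represents $k\xi$ for an integer $k\neq0$. Projecting this cycle to $N$, we obtain
\[
|\tau_*[T^2]|\leq|k\cdot\tau_*[T^2]|\leq C\cdot\size(\tau).\qedhere
\]
\end{proof}

\subsection{Tori in products}

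We say that a manifold is {\em of type (a)} if it is as in Theorem \ref{t:main2} (a). This class is closed under finite coverings. We use the following properties of a toral relatively hyperbolic group $\Gamma$ with peripheral family $\mathcal A$.

\begin{itemize}
\item[(R1)] The members of $\mathcal A$ are finitely generated and undistorted, and every subgroup isomorphic to $\Z^k$, $k\geq2$, is conjugate into one of them~\cite{Os1}.
\item[(R2)] The comparison map $H^k_b(\Gamma,\mathcal A;\R)\longrightarrow H^k(\Gamma,\mathcal A;\R)$ is surjective for $k\geq2$. This is due to Mineyev~\cite{Min} when $\mathcal A$ is empty; see Franceschini~\cite{Fra} for the general case.
\item[(R3)] A subgroup that is not virtually abelian is acylindrically hyperbolic. In particular, it has an infinite normal subgroup of infinite index~\cite{Os2,DGO}.
\end{itemize}

\begin{lem}\label{l:bounded}
If $M$ is of type (a), then every cohomology class of $M$ that vanishes on all toral classes is bounded.
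\end{lem}

\begin{proof}
Classes of degree zero are bounded, and $H_1(M)$ is spanned by toral classes. In degree $k\geq2$, such a class restricts to zero on each member of $\mathcal A$, because the homology of a torus is spanned by subtori. So it comes from $H^k(\pi_1(M),\mathcal A;\R)$, and (R2) applies.
\end{proof}

A map $\tau\colon T^j\longrightarrow M$ to a closed Riemannian manifold makes $\Z^j$ act isometrically on $\widetilde M$. Call $\ell\in H^1(T^j)=\Hom(\Z^j,\R)$ {\em $\tau$-short} if
\[
|\ell(v)|\leq d(x,vx)\quad\text{for all }v\in\Z^j,\ x\in\widetilde M.
\]
This condition depends only on the free homotopy class of $\tau$.

\begin{lem}\label{l:short}
If $\ell_1,\dots,\ell_j$ are $\tau$-short, then $|\langle\ell_1\cup\cdots\cup\ell_j,[T^j]\rangle|\leq2^j\size(\tau)$.
\end{lem}

\begin{proof}
Assume that $\tau$ realizes its size and that the left-hand side is not zero. It is then the covolume of the lattice $L=(\ell_1,\dots,\ell_j)(\Z^j)\subset\R^j$. Fix $x_0\in\widetilde M$ and define, by McShane's extension formula,
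\[
\Phi_i(x)=\inf_{v\in\Z^j}\bigl(\ell_i(v)+d(x,vx_0)\bigr).
\]
Since $\ell_i$ is $\tau$-short, $\Phi_i(x)\geq-d(x,x_0)$. The function $\Phi_i$ is $1$-Lipschitz, and $\Phi_i(vx)=\Phi_i(x)+\ell_i(v)$. Put $\Phi=(\Phi_1,\dots,\Phi_j)$. Then $\Phi\circ\tilde\tau$ descends to a homotopy equivalence $T^j\longrightarrow\R^j/L$, which must be surjective. So the covolume of $L$ is at most the volume of $\Phi(\tilde\tau(D_{T^j}))$. This set is covered by $\size(\tau)$ cubes of side $2$.
\end{proof}

\begin{thm}\label{t:thick}
Let $P=M_1\times\cdots\times M_s$ be a product of manifolds of type (a), and let $u\in H^j(P)$. There is a constant $C$ such that
\[
|\langle u,\tau_*[T^j]\rangle|\leq C\cdot\size(\tau)\quad\text{for every map }\tau\colon T^j\longrightarrow P.
\]
\end{thm}

\begin{proof}
Give $P$ a product metric and write $\tau=(\tau_1,\dots,\tau_s)$. Every $\tau_i$-short class is $\tau$-short. By the K\"unneth theorem and Lemma \ref{l:short}, it suffices to prove the following for $w\in H^k(M_i)$, $k\geq1$: the class $\tau_i^*w$ is a linear combination of products of $\tau_i$-short classes, and the sum of the absolute values of the coefficients is bounded independently of $\tau_i$.

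For $k=1$, represent $w$ by a closed form of norm at most $C$. Then $\tau_i^*w/C$ is $\tau_i$-short.

Let $k\geq2$. If the image of $\Z^j$ in $\pi_1(M_i)$ is cyclic, then $\tau_i^*w=0$. Otherwise, by (R1), $\tau_i$ factors up to free homotopy through one of the finitely many maps of tori $\iota_A\colon T_A\longrightarrow M_i$ that induce the inclusions of the peripheral subgroups $A$. Let $\ell\in\Hom(A,\R)$ and $x_0\in\widetilde M_i$. As $A$ is undistorted, there is a constant $C$ such that
\[
m|\ell(a)|\leq C\,d(x_0,a^mx_0)\leq C\bigl(m\,d(x,ax)+2d(x,x_0)\bigr)
\]
for all $a\in A$, $x\in\widetilde M_i$ and $m\geq1$. Letting $m\to\infty$, we see that $\ell/C$ is $\iota_A$-short. Thus $\iota_A^*w$ is a fixed polynomial in $\iota_A$-short classes, and these pull back to $\tau_i$-short classes.
\end{proof}

\section{Proof of Theorem \ref{t:main1}}\label{proof1}

Let $M$ be a closed oriented $3$-manifold. By geometrization~\cite{MT}, each prime summand of $M$ is aspherical, or $S^2\times S^1$, or a spherical space form. The space $B\pi_1(M)$ is the wedge of the aspherical summands, of one circle for each $S^2\times S^1$, and of classifying spaces of finite groups. So the classifying map is always injective on $H_0$ and $H_1$. It is injective on $H_2$ exactly when there is no summand $S^2\times S^1$, and on $H_3$ exactly when there is an aspherical summand. Hence (ii) and (iii) are equivalent.

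\subsection{The entropy inequality}

Assume (ii), and let $f$ be a self-map of $M$. We show that the spectral radius of $f_*$ on $H_k(M)$ is at most $e^{\htop(f)}$ for each $k$.

\subsection*{Case I: $k\leq1$}
This is trivial for $k=0$ and is Theorem \ref{known} (a) for $k=1$.

\subsection*{Case II: $k=2$}
Let $c_i\colon M\longrightarrow N_i$ be the pinch maps onto the aspherical summands. Since there is no summand $S^2\times S^1$, they induce an isomorphism $H_2(M)\cong\bigoplus_iH_2(N_i)$. Fix a norm on $H_2(M)$. By Theorem \ref{t:thick3} and (\ref{eq.compose}), there is a constant $C$ such that
\[
|f^n_*\tau_*[T^2]|\leq C\cdot\size(f^n\circ\tau)
\]
for all $\tau\colon T^2\longrightarrow M$ and all $n$. Every embedded sphere in $M$ separates, so $\mathcal N_2(M)$ is spanned by toral classes, by Theorem \ref{t:GT}. The spectral radius of $f_*$ on $\mathcal N_2(M)$ is therefore at most $e^{\eta(f)}$. Lemma \ref{l:null} and Proposition \ref{p:eta} finish this case.

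\subsection*{Case III: $k=3$}
Let $d=\deg(f)$. We may assume that $|d|\geq2$. By Wang~\cite[Cor. 4.3]{Wang} and geometrization, a closed oriented $3$-manifold with a self-map of degree greater than one is of one of three kinds: it has no aspherical summand, or it is finitely covered by a torus bundle over $S^1$, or it is finitely covered by $\Sigma\times S^1$ for a closed oriented hyperbolic surface $\Sigma$. The first kind is excluded by (ii). So $M$ is aspherical and $\Gamma=\pi_1(M)$ is torsion-free.

The endomorphism $\varphi$ of $\Gamma$ induced by $f$ has image of finite index, since $d\neq0$. We recall why it is injective. In the torus bundle case $\Gamma$ is virtually polycyclic, and $\ker\varphi$ has Hirsch length zero, so it is trivial. In the other case, Section \ref{covers} gives a $\varphi$-invariant subgroup of finite index in $\pi_1(\Sigma)\times\Z$. It has the form $S\times\Z$, with $S$ the group of a closed oriented hyperbolic surface. Its image under $\varphi$ has finite index, so $\varphi$ maps the center $\Z$ to itself and induces an endomorphism of $S$ with image of finite index. Proper subgroups of finite index in $S$ have larger first Betti number, and $S$ is Hopfian, so this is an automorphism of $S$. The image of $S\times\Z$ meets the center non-trivially, so $\varphi$ is non-zero on the center. Thus $\varphi$ is injective on $S\times\Z$, and hence on $\Gamma$.

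Let $M_n$ be the covering of $M$ with fundamental group $\varphi^n(\Gamma)$. Every map homotopic to $f^n$ lifts to a homotopy equivalence $M\longrightarrow M_n$. This lift has degree $\pm1$, so it is surjective and $M_n$ has $|d|^n$ sheets. It follows that $M_n$ is covered by $\size(f^n)$ unit balls, and
\[
|d|^n\vol(M)=\vol(M_n)\leq C\cdot\size(f^n)
\]
with $C$ independent of $n$. Hence $\log|d|\leq\eta(f)\leq\htop(f)$.

This proves that (ii) implies (i).

\subsection{Maps that violate the inequality}

Suppose that (ii) fails. We construct a self-map of $M$ for which (\ref{eq.EC}) is false. To compute entropy, we use the following fact. Let $g$ be a self-map of a compact metric space, let $A$ be closed with $g(A)\subset A$, and suppose that the set $K$ of points whose orbits never meet $A$ is compact. All recurrent points lie in $A\cup K$, so the variational principle gives
\begin{equation}\label{eq.filtration}
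\htop(g)=\max\{\htop(g|_A),\htop(g|_K)\}.
\end{equation}

The building block is a version of Shub's example~\cite{Shub}. Let $S$ be a triangulated $2$-sphere and $d\geq2$. Identify one triangle $\sigma_S$ with the unit disc in $\C$, and let $E$ be the closure of its complement. Define $q_d\colon S\longrightarrow S$ to be the identity on $E$, and put
\[
q_d(re^{i\vartheta})=2re^{id\vartheta}\quad\text{for }r\leq1/2.
\]
Extend $q_d$ over the remaining annulus by a map into the disc $E$. Then $q_d$ has degree $d$ and fixes the $1$-skeleton. Every point except the center of $\sigma_S$ eventually enters $E$, so $\htop(q_d)=0$.

\subsection*{$M$ has a summand $S^2\times S^1$}
Pinching onto this summand and projecting to its first factor gives a retraction $r$ of $M$ onto an embedded sphere $S$. The self-map $f=q_2\circ r$ of $M$ has image $S$ and restricts to $q_2$ on $S$. So $\htop(f)=0$, whereas $f_*[S]=2[S]\neq0$.

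\subsection*{$M$ is a connected sum of spherical space forms}
This case includes $S^3$. Cut $M$ along a non-empty finite family of disjoint separating spheres into pieces with finite fundamental groups. Triangulate $M$ so that the spheres are subcomplexes, and choose a triangle $\sigma_S$ in each sphere $S$.

\begin{prop}\label{p:piece}
Let $W$ be one of the pieces, let $G=\pi_1(W)$, and let $m$ be the number of tetrahedra in $\widetilde W$. For every $d\geq2$ with $d\equiv1\pmod{|G|}$, there is a map $g\colon W\longrightarrow W$ that equals $q_d$ on each boundary sphere and satisfies $\htop(g)\leq\log m$.
\end{prop}

\begin{proof}
Let $A=W^{(1)}\cup\partial W$. Define $g$ to be the identity on $W^{(1)}$ and $q_d$ on each boundary sphere. Then $\htop(g|_A)=0$.

The manifold $\widetilde W$ is $S^3$ with finitely many open balls removed. So $\pi_2(W)=H_2(\widetilde W;\Z)$ is generated by the boundary spheres of $\widetilde W$, and their sum is zero. It follows that $\pi_2(A)\longrightarrow\pi_2(W)$ is surjective, and that
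\begin{equation}\label{eq.coinv}
|G|\sum_{S\subset\partial W}[S]=0\quad\text{in the coinvariants }\pi_2(W)_G.
\end{equation}

For the moment, extend $g$ by the identity over the triangles that do not lie in $\partial W$. The difference cochain between this map and the inclusion $W^{(2)}\hookrightarrow W$ takes the value $(d-1)[S]$ on $\sigma_S$ and vanishes on the other triangles. Under Poincar\'e duality with local coefficients,
\[
H^3(W,\partial W;\pi_2(W))\cong\pi_2(W)_G,
\]
the obstruction class to extending $g$ over $W$ thus corresponds to $\pm(d-1)\sum_S[S]$. This is zero by (\ref{eq.coinv}). So $g$ becomes extendable after it is altered, on each triangle not in $\partial W$, by a suitable element of $\pi_2(W)$. These elements come from $\pi_2(A)$. Identifying such a triangle with the unit disc, we can therefore realize the alteration by a map that equals $z\mapsto2z$ for $|z|\leq1/2$ and sends the remaining annulus into $A$. By (\ref{eq.filtration}), the resulting self-map $g$ of $W^{(2)}$ has zero entropy.

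It remains to choose the extension over the tetrahedra. Identify every tetrahedron of $W$, and accordingly each of the tetrahedra $\tilde e_1,\dots,\tilde e_m$ of $\widetilde W$, with the unit ball $B\subset\R\times\C$. Choose disjoint closed balls $B_1,\dots,B_m$ in the interior of $B$, with a common radius $\rho<1$ and with centers on the axis $\R\times\{0\}$.

Let $e$ be a tetrahedron of $W$, and lift $g|_{\partial e}$ to $\widetilde W^{(2)}$. The lift is null-homotopic in $\widetilde W$, so its class in $H_2(\widetilde W^{(2)};\Z)$ is $\sum_ln_l[\partial\tilde e_l]$ for some integers $n_l$. Map $B_l\subset e$ to $\tilde e_l$ by the homothety onto $B$ of ratio $1/\rho$, followed by
\[
(t,re^{i\vartheta})\longmapsto(t,re^{in_l\vartheta}).
\]
The restriction to $\partial B_l$ represents $n_l[\partial\tilde e_l]$. Since $\widetilde W^{(2)}$ is simply connected, the Hurewicz theorem lets us extend over the rest of $e$ with values in $\widetilde W^{(2)}$. Projecting to $W$ defines $g$ on $e$.

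An orbit avoids $W^{(2)}$ if and only if it stays in the union of the small balls, so the set $K$ of points with this property is compact. On each small ball, $g$ multiplies the distance to the axis by $1/\rho$. Hence $K$ lies on the axes. There $g$ expands lengths by $1/\rho$, so a point of $K$ is determined by the sequence of small balls that it visits. This embeds $g|_K$ in a subshift in which each symbol has at most $m$ successors. By (\ref{eq.filtration}), $\htop(g)\leq\log m$.
\end{proof}

Choose $d\geq2$ congruent to $1$ modulo the orders of the fundamental groups of all the pieces. The maps of Proposition \ref{p:piece} glue to a self-map $f$ of $M$. It preserves each piece and has degree $d$ on each boundary sphere, so $\deg(f)=d$. Its entropy is bounded independently of $d$. For large $d$, it violates (\ref{eq.EC}).

Thus (i) implies (ii), and Theorem \ref{t:main1} is proved.

\subsection{Consequences and an example}

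Corollary \ref{c:katok} follows by lifting the map to an oriented finite covering, as in Section \ref{covers}. For Corollary \ref{c:shub}, either Theorem \ref{t:main1} applies, or all summands are spherical space forms. In the latter case $M$ is a rational homology sphere, and Theorem \ref{known} (b) applies.

The next example shows that Case II gives information which is not visible in the other degrees.

\begin{ex}
Let $\psi$ be a diffeomorphism of a closed oriented hyperbolic surface that acts trivially on homology and fixes a non-separating simple closed curve $c$ pointwise. For instance, take a Dehn twist about an essential separating curve disjoint from $c$; then the mapping torus $M$ of $\psi$ is a non-geometric graph manifold. The first integral homology of the torus $T=c\times S^1\subset M$ is a direct summand of that of $M$, so $M$ retracts onto $T$. Compose a retraction with multiplication by $m\geq2$ on $T$. This self-map of $M$ has degree zero and entropy $2\log m$. Its spectral radius is $m$ on $H_1(M)$ and $m^2$ on $H_2(M)$. By Theorem \ref{t:main1}, it minimizes entropy among all continuous maps in its homotopy class, whereas Manning's bound gives only $\log m$.
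\end{ex}

\section{Proof of Theorem \ref{t:main2}}\label{proof2}

In a product, the null space need not be spanned by toral classes: it contains the product of a circle with any class. We therefore filter homology by the dimension of a torus factor, and apply the semi-norm to the remaining factor.

\subsection{Products of manifolds of type (a)}

\begin{prop}\label{p:products}
Suppose that $P$ has a finite covering $p\colon P'=M_1\times\cdots\times M_s\longrightarrow P$, where all $M_i$ are of type (a). Then every self-map $g$ of $P$ satisfies $\log\spr(g)\leq\eta(g)$.
\end{prop}

\begin{proof}
For $j\geq0$, let $F_j\subset H_*(P)$ be the span of all classes
\begin{equation}\label{eq.Fj}
x=\mu_*([T^j]\times z),
\end{equation}
where $X$ is a finite connected complex, $z\in H_*(X)$, and $\mu\colon T^j\times X\longrightarrow P$ is a map. These subspaces are $g_*$-invariant, and
\[
H_*(P)=F_0\supset F_1\supset\cdots\supset F_{\dim P+1}=0.
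\]
It is enough to bound the spectral radius on each $F_j/F_{j+1}$. For this we show that
\begin{equation}\label{eq.goal}
\limsup_{n\to\infty}\frac1n\log|\langle\omega,g^n_*x\rangle|\leq\eta(g)
\end{equation}
whenever $x$ is as in (\ref{eq.Fj}) and $\omega\in H^*(P)$ vanishes on $F_{j+1}$.

We first describe $p^*\omega$. For each $i$, choose toral classes that form a basis of the span of all toral classes of $M_i$, and complete them to a homogeneous basis of $H_*(M_i)$. In the dual basis, the vectors dual to the added classes are bounded, by Lemma \ref{l:bounded}. The cross products of the chosen classes form a basis of $H_*(P')$. Define the {\em weight} of such a product to be the sum of the degrees of its toral factors. A basis element of weight $w$ is mapped by $p_*$ into $F_w$, and its dual has the form $u\cup b$, where $\deg u=w$ and $b$ is bounded. Since $\omega$ vanishes on $F_{j+1}$, we obtain a finite sum
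\begin{equation}\label{eq.omega}
p^*\omega=\sum_\alpha u_\alpha\cup b_\alpha,\qquad\deg u_\alpha\leq j,\quad b_\alpha\text{ bounded}.
\end{equation}

Next we arrange that all the maps $g^n\circ\mu$ lift to $P'$. Let $q$ be the index of a normal subgroup of finite index in $\pi_1(P)$ that is contained in $\pi_1(P')$. Replace each of $T^j$ and $X$ by the covering that corresponds to the intersection of all subgroups of index at most $q$ in its fundamental group, and replace $z$ by its transfer. This multiplies $x$ by a positive integer. Now $g^n\circ\mu$ has a lift $\mu_n\colon T^j\times X\longrightarrow P'$ for every $n$. Denote the restrictions of $\mu_n$ to the two factors by $\tau_n$ and $\nu_n$, and the restriction of $\mu$ to $T^j$ by $\tau$.

By Lemma \ref{l:split}, $\mu_n^*b_\alpha=1\times\nu_n^*b_\alpha$. So the terms of (\ref{eq.omega}) with $\deg u_\alpha<j$ vanish on $(\mu_n)_*([T^j]\times z)$, and
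\[
\langle\omega,g^n_*x\rangle=\sum_{\deg u_\alpha=j}\pm\,\langle u_\alpha,(\tau_n)_*[T^j]\rangle\cdot\langle b_\alpha,(\nu_n)_*z\rangle.
\]
By (\ref{eq.bounded}), the second factor of each term is bounded independently of $n$. The first factor is constant if $j=0$. If $j\geq1$, Theorem \ref{t:thick} bounds it by a constant times $\size(\tau_n)$. Since $P$ and $P'$ have the same universal covering and homotopies lift, $\size(\tau_n)$ and $\size(g^n\circ\tau)$ agree up to a bounded factor. Hence
\[
|\langle\omega,g^n_*x\rangle|\leq C\cdot\size(g^n\circ\tau)
\]
with $C$ independent of $n$. This proves (\ref{eq.goal}).
\end{proof}

\subsection{Locally symmetric factors}

Let $M$ be as in Theorem \ref{t:main2}, and let $f$ be a self-map of $M$. A closed locally symmetric space of non-positive curvature has a finite covering diffeomorphic to the product of a torus with irreducible locally symmetric spaces of non-compact type; see~\cite{Eb} for the splitting of the torus. The torus and the factors of rank one are of type (a). By Section \ref{covers}, we may thus assume that $\Gamma=\pi_1(M)$ has finite index in a group $\Delta_0\times\Pi_0$ of the following kind. The group $\Pi_0$ is the fundamental group of a product of manifolds of type (a). The group $\Delta_0$ is a product of torsion-free irreducible cocompact lattices in connected semisimple Lie groups of real rank at least two, with trivial center and no compact factors. Let $G$ be the product of these Lie groups. Either $\Delta_0$ or $\Pi_0$ may be trivial.

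We need two theorems of Margulis on such an irreducible lattice~\cite[Chapters IV and IX]{Mar}. Every non-trivial normal subgroup has finite index, and the first cohomology vanishes for every finite-dimensional real representation.

Put $\Delta=\Gamma\cap\Delta_0$, and let $\varphi$ be the endomorphism of $\Gamma$ induced by $f$.

\begin{lem}\label{l:invariant}
$\varphi(\Delta)\subset\Delta$.
\end{lem}

\begin{proof}
By the normal subgroup theorem, a homomorphism from an irreducible lattice as above to a torsion-free group is trivial or injective. If the target is toral relatively hyperbolic, then injectivity is excluded by (R3) and the same theorem. The group $\Delta$ contains a product of such lattices with finite index. So every homomorphism $\Delta\longrightarrow\Pi_0$ has finite image, and is therefore trivial.
\end{proof}

Thus $\varphi$ induces an endomorphism of $\Gamma/\Delta\subset\Pi_0$. This group contains $\Gamma\cap\Pi_0$ with finite index. Choose a subgroup $\Pi\subset\Gamma\cap\Pi_0$ of finite index that is preserved by all endomorphisms of $\Gamma/\Delta$. Its preimage in $\Gamma$ is $\Delta\times\Pi$, and this preimage is $\varphi$-invariant. After lifting $f$ once more, we may assume that $M$ is homotopy equivalent to $Y\times P$, where $Y$ is the locally symmetric space with fundamental group $\Delta$, and $P$ is the covering of the product of manifolds of type (a) with fundamental group $\Pi$. Note that $P$ satisfies the hypothesis of Proposition \ref{p:products}.

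As in~\cite{Neo}, we use the inclusions and projections of the factors to define self-maps
\[
f_Y=p_Y\circ f\circ\iota_Y\quad\text{and}\quad f_P=p_P\circ f\circ\iota_P
\]
of $Y$ and $P$.

\begin{lem}\label{l:rigid}
$\spr(f_Y)=1$.
\end{lem}

\begin{proof}
The vanishing of $H^1$ for all finite-dimensional real representations passes to direct products and to overgroups of finite index, so it holds for $\Delta$. By Weil's criterion~\cite{Weil}, every $G$-conjugacy class in $\Hom(\Delta,G)$ is open. This space is semialgebraic and so has finitely many components. Hence there are only finitely many conjugacy classes.

Fix a finite generating set of $\Delta$. It follows that there is a constant $C$ with the following property: for every endomorphism of $\Delta$, some point of $\widetilde Y$ is moved by at most $C$ by the images of all the generators. After conjugation in $\Delta$, this point lies in a fixed compact set, which leaves finitely many possibilities for the endomorphism. So the iterates of $f_Y$ lie in finitely many homotopy classes, and every eigenvalue of $(f_Y)_*$ is zero or a root of unity. The eigenvalue $1$ occurs on $H_0(Y)$.
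\end{proof}

By Lemma \ref{l:invariant} and asphericity, $p_P\circ f\simeq f_P\circ p_P$. Therefore $f^*(1\times v)=1\times f_P^*v$ for $v\in H^*(P)$. For $u\in H^*(Y)$, the class $f^*(u\times1)$ differs from $f_Y^*u\times1$ by terms of positive degree in $P$. So $f^*$ is block triangular with respect to the degree in $P$, with diagonal part $f_Y^*\otimes f_P^*$. Lemma \ref{l:rigid} gives
\[
\spr(f)=\spr(f_Y)\cdot\spr(f_P)=\spr(f_P).
\]
Moreover $f_P^n\simeq p_P\circ f^n\circ\iota_P$, so $\eta(f_P)\leq\eta(f)$ by (\ref{eq.compose}). Propositions \ref{p:products} and \ref{p:eta} now yield
\[
\log\spr(f)=\log\spr(f_P)\leq\eta(f_P)\leq\eta(f)\leq\htop(f),
\]
which proves Theorem \ref{t:main2}.

\end{document}
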